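\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ch}{\hat{\mathbb{C}}}
\newcommand{\Mob}{\mathcal{M}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Convergents of the Rogers-Ramanujan Continued Fraction]
{On the Density of the Convergents of the Rogers-Ramanujan Continued Fraction on the Unit Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q=\exp(2\pi it)$, where $t$ is any irrational number. We prove that the convergents of the Rogers-Ramanujan continued fraction at $q$ are dense in the Riemann sphere. Bowman and Mc Laughlin had proved divergence for a set of $t$ of measure zero, and had exhibited ten limit points on a subset of it.

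We also prove that the sequence of convergents is recurrent, so that general convergence on the unit circle occurs only at roots of unity. Finally, triples of consecutive convergents are dense in $\Ch^3$, except possibly when the partial quotients in the nearest integer expansion of $t$ tend to infinity.
\end{abstract}

\maketitle

\section{Introduction}

The Rogers-Ramanujan continued fraction is $R(q)=q^{1/5}/K(q)$, where
\[
K(q):=1+\cfrac{q}{1+\cfrac{q^{2}}{1+\cfrac{q^{3}}{1+\ddots}}}.
\]
Let $K_n(q)=P_n/Q_n$ be its $n$-th convergent, so that $K_0=1$ and $K_1=1+q$. We regard $K_n(q)$ as a point of the Riemann sphere $\Ch$. Throughout, $\phi=(1+\sqrt5)/2$.

For $|q|<1$ convergence follows from Worpitzky's theorem \cite{LW92}, and for $|q|>1$ the limits of the odd and the even convergents were determined in \cite{ABJL92}. Schur \cite{S17} proved that $K(q)$ converges at a primitive $m$-th root of unity if and only if $5\nmid m$.

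Now let $q=\exp(2\pi it)$ with $t$ irrational, and let $a_i$ and $d_i$ be the partial quotients and the denominators of the regular continued fraction of $t$. Bowman and Mc Laughlin \cite{BM04} proved that $K(q)$ diverges if $a_{i+1}\ge\phi^{d_i}$ infinitely often. Ciolan and Neiss \cite{CN15} weakened this condition near $q=-1$. Both results concern sets of measure zero, and the survey \cite{BR25} records the convergence question on the circle as unresolved. Lubinsky \cite{L03} and V.~I.~Buslaev \cite{B03} studied the fraction with partial numerators $zq^n$ in the disc $|z|<1$, which has our case on its boundary.

Bowman and Mc Laughlin also asked what forms the divergence can take. They constructed uncountably many $q$ for which the convergents have at least ten limit points. We determine the set of limit points for every irrational $t$.

\begin{theorem}\label{T:1}
Let $|q|=1$ and suppose that $q$ is not a root of unity. Then every point of $\Ch$ is the limit of a subsequence of $\{K_n(q)\}$.
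\end{theorem}

The same then holds for the convergents of $R(q)$. The theorem applies, for example, to $q=(3+4i)/5$ and to $q=\exp(2\pi i\phi)$. The first step of the proof is the following recurrence property.

\begin{proposition}\label{P:1}
For $q$ as in Theorem \ref{T:1}, there are integers $n_j\to+\infty$ such that $K_{n_j+n}(q)\to K_n(q)$ for every $n\ge0$.
\end{proposition}

This settles the question of general convergence, a notion due to Jacobsen \cite{J86}. Put
\[
S_n(w)=\frac{P_n+wP_{n-1}}{Q_n+wQ_{n-1}}.
\]
One says that $K(q)$ \emph{converges generally} to $f\in\Ch$ if $S_n(v_n)\to f$ and $S_n(w_n)\to f$ for two sequences $\{v_n\},\{w_n\}\subset\Ch$ whose chordal distance has positive lower limit. It is shown in \cite{BM04} that $K(q)$ converges generally at all roots of unity, and fails to do so on an uncountable set of measure zero.

\begin{corollary}\label{C:1}
Let $|q|=1$. Then $K(q)$ converges generally if and only if $q$ is a root of unity.
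\end{corollary}

For most $t$ one can prescribe the limits of three consecutive convergents. Let $\langle x\rangle$ be the distance from $x$ to the nearest integer, and put
\begin{equation}\label{E:tk}
t_0=\langle t\rangle,\qquad t_{k+1}=\langle 1/t_k\rangle .
\end{equation}
Up to sign, these are the tails of the nearest integer continued fraction of $t$.

\begin{theorem}\label{T:2}
Let $q=\exp(2\pi it)$, where $t$ is irrational and $t_k$ does not tend to $0$. Then every point of $\Ch^3$ is the limit of a subsequence of the triples $(K_{n-2}(q),K_{n-1}(q),K_n(q))$.
\end{theorem}

Remark: The hypothesis holds for every quadratic irrational, and for almost every $t$ by the ergodicity of the nearest integer map \cite{N81}. The number three is best possible. Indeed $S_n$ maps $-1,\infty,0,q^{n+1}$ to $K_{n-2},K_{n-1},K_n,K_{n+1}$, so the cross-ratio of four consecutive convergents lies on a fixed circle.

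The proofs use an exact formula relating the continued fraction at $t$ to the one at $1/t$. Formulas of this kind come from the monodromization method of V.~S.~Buslaev and Fedotov; see Fedotov and Sandomirskiy \cite{FS15}, who obtain one for the Maryland model. Ours is given by a state integral. That such integrals solve two dual $q$-difference equations is well known; see \cite{GW22} and, for Nahm sums, \cite{GRW26}. What matters here is that the resulting matrix is unitary on a line. This yields explicit bounds, from which we show that a certain semigroup of M\"obius maps contains a large group. (For other uses of M\"obius semigroups in the study of continued fractions see \cite{JS16}.) The numerical part of the argument is confined to a few constants and to Table \ref{Ta:1}, and can be checked with a calculator.

\section{Recurrence of the Convergents}

For a $2\times2$ matrix $g$ with $|\det g|=1$ and operator norm $\|g\|$, put
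\[
\ell(g)=\log\|g\|,\qquad N(g)=\tr(g^*g)=2\cosh2\ell(g),\qquad \theta(g)=(g^*)^{-1}.
\]
Then $\ell(g^{-1})=\ell(\theta(g))=\ell(g)$. We write $\doteq$ for equality up to a constant factor of modulus one, and use the same letter for a matrix and for its image in the M\"obius group $\Mob=PSL_2(\CC)$. In $\Mob$ we have $\theta(g)=\iota g\iota$, where $\iota(z)=-1/\bar z$ is the antipodal map. Let
\[
T(x)=\begin{pmatrix}e^{-\pi ix}&1\\1&0\end{pmatrix},\qquad
\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Direct calculation gives
\begin{gather}
T(x+1)=-\sigma T(x)\sigma,\qquad T(x)^*=T(-\bar x),\label{E:T1}\\
T(x)JT(x)=-J,\qquad \diag(1,i)\,T(x)\sigma=i\,T(x+\tfrac12)\diag(1,i).\label{E:T2}
\end{gather}

Let $\omega,\omega'$ be real numbers with irrational ratio. By \eqref{E:T1}, the rules
\[
C_\omega(x)=T\Big(\frac{x+\omega/2}{\omega'}\Big),\qquad C_{\omega'}(x)=\sigma,\qquad
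C_{\lambda+\mu}(x)\doteq C_\lambda(x)C_\mu(x+\lambda)
\]
consistently define, up to $\doteq$, entire matrix functions $C_\lambda=C^{\omega,\omega'}_\lambda$ for all $\lambda\in\ZZ\omega+\ZZ\omega'$, and
\begin{equation}\label{E:sym}
\theta(C_\lambda(x))\doteq C_{-\lambda}(-\bar x).
\end{equation}
Write $C^t=C^{t,1}$, so that $C^{\omega,\omega'}_\lambda(x)\doteq C^{\omega/\omega'}_{\lambda/\omega'}(x/\omega')$. For integers $m\ge1$ and $p$,
\begin{equation}\label{E:prod}
C^t_{mt-p}(0)\doteq T(\tfrac12t)\,T(\tfrac32t)\cdots T((m-\tfrac12)t)\,\sigma^p .
\end{equation}
Put $\epsilon=e^{-\pi it/2}$, so that $q=e^{2\pi it}=\epsilon^{-4}$, and let $z_n=C^t_{nt}(0)(\infty)$ for $n\in\ZZ$. The numbers $b_n=\epsilon^{2n+1}$ satisfy $b_{n-1}b_n=q^{-n}$. Hence, by an equivalence transformation,
\begin{equation}\label{E:z}
z_{n+1}=b_0+\cfrac{1}{b_1+\dots+\cfrac1{b_n}}=\epsilon K_n(q)\qquad(n\ge0).
\end{equation}
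Also $z_0=\infty$ and $z_{-1}=0$.

We say that a matrix function $V$ \emph{carries} $C$ to $C'$ if
\[
V(x)C_\lambda(x)\doteq C'_\lambda(x)V(x+\lambda)\qquad\text{for all }\lambda .
\]
It is enough to check this for two generators $\lambda$. If moreover $V'$ carries $C'$ to $C''$, then $V'V$ carries $C$ to $C''$. By \eqref{E:T2}, $J$ carries $C^{\omega,\omega'}$ to $C^{-\omega,\omega'}$, and $\diag(1,i)$ carries it to $C^{\omega+\omega',\omega'}$. Thus, for either sign and any $a\in\ZZ$,
\begin{equation}\label{E:const}
\text{a constant matrix in $SU(2)$ carries $C^{\omega,\omega'}$ to $C^{\pm\omega+a\omega',\omega'}$.}
\end{equation}

\begin{lemma}\label{L:W}
Let $\omega,\omega'>0$ have irrational ratio. There is an entire function $W:\CC\to SL_2(\CC)$ which carries $C^{\omega,\omega'}$ to $C^{\omega',\omega}$ and satisfies $W(-\bar x)=\theta(W(x))$. For real $s,y$ with $|s|\le\omega$,
\begin{equation}\label{E:W}
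\ell(W(s+iy))\le\frac{|s|}{\omega}\left(\log\phi+\frac{\pi y}{\sqrt5\,\omega'}
+\frac{\pi^2}{3\sqrt3\,\omega'^2}\Big(y^2+\frac{\omega^2-s^2}{3}\Big)\right).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the double sine function with periods $\omega,\omega'$. We use the following standard facts (\cite[Appendix A]{KLS02}, \cite[Section III A]{R97}). The function $\mathcal S$ is meromorphic, real on the real axis, and symmetric in $\omega,\omega'$. Its poles are simple and are the points $m\omega+n\omega'$ with integers $m,n\ge1$. It satisfies $\mathcal S(\zeta)=2\sin(\pi\zeta/\omega')\,\mathcal S(\zeta+\omega)$. In each vertical strip, $\log|\mathcal S(\zeta)|=O(|\im\zeta|)$ for $|\im\zeta|\ge1$.

Put $F(\zeta)=\mathcal S(\zeta+\omega+\omega')$. Its poles lie in $[0,\infty)$, and
\begin{equation}\label{E:F}
F(\zeta-\omega)=-2\sin(\pi\zeta/\omega')F(\zeta).
\end{equation}
Iterating \eqref{E:F} shows that, when $\re\zeta$ is bounded below and $|\im\zeta|\ge1$,
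\[
\log|F(\zeta)|\le-\frac{\pi}{\omega\omega'}\re\zeta\,|\im\zeta|+O(|\zeta|).
\]
Let $\gamma$ be the contour $\re\zeta=|\im\zeta|-1$, directed upwards, and set
\[
\psi(x)=\frac1{2\pi i}\int_\gamma F(\zeta)\exp\Big(-\frac{\pi ix\zeta}{\omega\omega'}\Big)\,d\zeta .
\]
Since $F$ has Gaussian decay along $\gamma$, the function $\psi$ is entire and $|\psi(x)|\le\exp(O(1+|x|^2))$. It is real on the imaginary axis, so $\psi(-\bar x)=\overline{\psi(x)}$. Moving $\gamma$ across the pole at $0$ shows that $\psi(iy)$ has a nonzero limit as $y\to-\infty$, so $\psi\not\equiv0$. By \eqref{E:F} and a shift of $\gamma$ to the left,
\begin{equation}\label{E:psi}
\psi(x+\omega)-\psi(x-\omega)=ie^{-\pi ix/\omega'}\psi(x).
\end{equation}
The same holds with $\omega$ and $\omega'$ interchanged. Define
\[
\Psi(x)=\begin{pmatrix}
\psi(x+\frac{\omega+\omega'}2)&\psi(x+\frac{\omega'-\omega}2)\\[3pt]
\psi(x+\frac{\omega-\omega'}2)&-\psi(x-\frac{\omega+\omega'}2)
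\end{pmatrix}.
\]
Equation \eqref{E:psi} at the points $x+(\omega\pm\omega')/2$ gives the first of the relations
\[
\Psi(x+\omega)=\sigma\Psi(x)\,T\Big(\frac{x+\omega/2}{\omega'}\Big),\qquad
\Psi(x+\omega')=T\Big(\frac{x+\omega'/2}{\omega}\Big)\Psi(x)\sigma .
\]
The second follows because interchanging $\omega$ and $\omega'$ transposes $\Psi$. So $\det\Psi$ has the periods $\omega$ and $\omega'$, and is constant. On the imaginary axis $\Psi$ has the form $\left(\begin{smallmatrix}a&b\\ \bar b&-\bar a\end{smallmatrix}\right)$ and is not identically zero. Hence $\det\Psi<0$, and for a suitable constant $c$ the function $W=cJ\Psi$ has determinant $1$ and is unitary on the imaginary axis. By reflection, $W(-\bar x)=\theta(W(x))$. The two relations for $\Psi$, together with $\sigma J\sigma=TJT=-J$, show that $W$ carries $C^{\omega,\omega'}$ to $C^{\omega',\omega}$.

By symmetry it suffices to prove \eqref{E:W} for $0\le s\le\omega$. The function $\ell(W)$ is subharmonic, is $O(1+y^2)$ in this strip, and vanishes for $s=0$. For $s=\omega$ it equals
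\[
\ell\Big(T\Big(\frac{iy+\omega/2}{\omega'}\Big)\Big)=f(\pi y/\omega'),\qquad f(v)=\operatorname{arsinh}(e^v/2).
\]
Here $f(0)=\log\phi$, $f'(0)=1/\sqrt5$, and $f''=u(1+u^2)^{-3/2}\le2/(3\sqrt3)$, where $u=e^v/2$. So \eqref{E:W} holds on both edges of the strip. Its right side is harmonic inside, and the Phragm\'en-Lindel\"of principle completes the proof.
\end{proof}

Fix an irrational $t$ and let $t_k\in(0,\frac12)$ be given by \eqref{E:tk}. Note that
\begin{equation}\label{E:two}
1/t_k\ge2+t_{k+1}.
\end{equation}
Put $\omega_{-1}=1$ and $\omega_k=t_0\cdots t_k$. Then $\omega_k\to0$ and $\omega_{k+1}\in\pm\omega_{k-1}+\ZZ\omega_k$. By \eqref{E:const}, some $V\in SU(2)$ carries $C^t$ to $C^{\omega_0,\omega_{-1}}$. Let $W_k$ be the function of Lemma \ref{L:W} for the pair $(\omega_k,\omega_{k-1})$, multiplied on the left by a constant in $SU(2)$ so that it carries $C^{\omega_k,\omega_{k-1}}$ to $C^{\omega_{k+1},\omega_k}$. For $k\ge1$ define
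\[
Z_k=W_{k-1}\cdots W_0V,\qquad U_k=Z_k(0),\qquad Y_k(x)=Z_k(\omega_{k-1}x)U_k^{-1}.
\]
Then $U_k\in SU(2)$, $\det Y_k=1$, $Y_k(0)=I$ and $Y_k(-\bar x)=\theta(Y_k(x))$. Since $Z_k$ carries $C^t$ to $C^{\omega_k,\omega_{k-1}}$, we obtain the basic formula
\begin{equation}\label{E:ren}
U_k\,C^t_{\omega_{k-1}\mu}(0)\,U_k^{-1}\doteq C^{t_k}_\mu(0)\,Y_k(\mu)\qquad(\mu\in\ZZ t_k+\ZZ).
\end{equation}
From now on $r=\sqrt2-1$.

\begin{lemma}\label{L:Y}
For each $k\ge1$ there are $c_0,c_1,c_2\ge0$, bounded by an absolute constant, such that
\[
\ell(Y_k(s+iy))\le|s|\,(c_0+c_1y+c_2y^2)\qquad(|s|\le1,\ y\in\RR).
\]
If $t_{k-1}\le r$, then $c_0\le1.03$, $c_1\le0.71$ and $c_2\le0.36$.
\end{lemma}

\begin{proof}
Let $r_j=\omega_{k-1}/\omega_{k-1-j}\le2^{-j}$. Adding the bounds \eqref{E:W} for the factors $W_{k-1-j}$ gives the inequality with
\begin{gather*}
c_0=\log\phi\sum r_j+\frac{\pi^2}{9\sqrt3}\sum r_{j+1}t_{k-1-j},\\
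c_1=\frac{\pi}{\sqrt5}\sum r_jr_{j+1},\qquad c_2=\frac{\pi^2}{3\sqrt3}\sum r_jr_{j+1}^2,
\end{gather*}
where the sums run over $0\le j<k$. Suppose that $r_1=t_{k-1}\le r$. By \eqref{E:two}, $1/r_{j+1}\ge2/r_j+1/r_{j-1}$, so $r_j\le r^j$ by induction. Therefore
\begin{gather*}
c_0\le\frac{\log\phi}{1-r}+\frac{\pi^2}{9\sqrt3}\Big(r^2+\frac{r^2}{2(1-r)}\Big)<1.03,\\
c_1\le\frac{\pi}{\sqrt5}\,\frac r{1-r^2}<0.71,\qquad
c_2\le\frac{\pi^2}{3\sqrt3}\,\frac{r^2}{1-r^3}<0.36 .\qedhere
\end{gather*}
\end{proof}

Let $\bs=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices. Each $g\in SL_2(\CC)$ can be written as $u_0I+\mathbf u\cdot\bs$, where $u_0\in\CC$, $\mathbf u\in\CC^3$ and $u_0^2-\mathbf u\cdot\mathbf u=1$; the dot product is bilinear. Then
\begin{equation}\label{E:pauli}
\theta(g)=\bar u_0I-\bar{\mathbf u}\cdot\bs,\qquad N(g)=2(|u_0|^2+|\mathbf u|^2).
\end{equation}
Combining the last identity with the real part of $\det g=1$ gives
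\begin{equation}\label{E:parts}
(\re u_0)^2+|\im\mathbf u|^2=\cosh^2\ell(g),\qquad (\im u_0)^2+|\re\mathbf u|^2=\sinh^2\ell(g).
\end{equation}

Let $\Gamma=\Gamma(t)$ be the set of all limits in $\Mob$ of sequences $C^t_{\lambda_j}(0)$, where $\lambda_j=n_jt-p_j\to0$ and $n_j,p_j\in\ZZ$. Let $\Gamma^+$ be the set of those limits which can be obtained with $n_j\to+\infty$. Clearly $\Gamma$ is closed and contains $I$, and $\theta(\Gamma)=\Gamma$ by \eqref{E:sym}. If $C^t_{\lambda_j}(0)\to g$ and $\mu\in\ZZ t+\ZZ$ is fixed, then
\begin{equation}\label{E:shift}
C^t_{\lambda_j+\mu}(0)\doteq C^t_{\lambda_j}(0)\,C^t_\mu(\lambda_j)\longrightarrow g\,C^t_\mu(0).
\end{equation}
A diagonal argument now gives $\Gamma\Gamma\subset\Gamma$ and $\Gamma^+\Gamma\subset\Gamma^+$. Hence
\[
G=\Gamma\cap\Gamma^{-1}
\]
is a closed subgroup of $\Mob$ with $\theta(G)=G$. The symmetry $\theta$ provides an open condition for membership in $G$.

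\begin{lemma}\label{L:unit}
Let $g\in\Gamma$ be represented by a matrix with $|\det g|=1$ and trace $\tau$. Each of the following conditions implies that $g\in G$.
\begin{itemize}
\item[(i)] $|\tau|^2+2>N(g)$.
\item[(ii)] $\det g=-1$ and $|\tau|^4-(N(g)-2)|\tau|^2+4-4(\im\tau)^2>0$.
\item[(iii)] $\det g=-1$ and $\sinh^4\ell(g)+(\im\tau)^2<1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We may assume $\det g=1$. By \eqref{E:pauli}, the element $h=g\theta(g)\in\Gamma$ has the real trace
\[
2(|u_0|^2-|\mathbf u|^2)=|\tau|^2-N(g)>-2 .
\]
Since $|u_0|^2=|1+\mathbf u\cdot\mathbf u|\le1+|\mathbf u|^2$, this trace is at most $2$. Equality forces $\mathbf u$ and $u_0$ to be real, and then $h=I$. So $h$ is elliptic or the identity, and $h^{-1}$ is a limit of positive powers of $h$. Thus $g^{-1}=\theta(g)h^{-1}\in\Gamma$.

(ii) We have $g^2=\tau g+I$, so
\[
|\tr g^2|^2+2-N(g^2)=|\tau^2+2|^2-|\tau|^2N(g)-2\re\tau^2 .
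\]
This equals the expression in (ii). By (i), $g^2\in G$, and so $g^{-1}=gg^{-2}\in\Gamma$.

(iii) As $N(g)-2=4\sinh^2\ell(g)$, the expression in (ii) equals
\[
\big(|\tau|^2-2\sinh^2\ell(g)\big)^2+4\big(1-\sinh^4\ell(g)-(\im\tau)^2\big).\qedhere
\]
\end{proof}

We shall verify (iii) for the right side of \eqref{E:ren}, with suitable $k$ and $\mu$.

\begin{lemma}\label{L:pert}
Let $t_{k-1}\le r$, $\mu\in[-1,1]$ and $\rho=1.03|\mu|$. Let $A$ be a matrix with $\det A=-1$ and $\tr A=\alpha+i\beta$, where $\alpha,\beta\in\RR$. Put $N=N(A)$ and $\nu=\sqrt{N-2-\alpha^2}$. Then $\nu$ is real, and $g=AY_k(\mu)$ satisfies $\sinh\ell(g)\le\xi$ and $|\im\tr g|\le\eta$, where
\begin{align*}
\xi&=\tfrac12\big(\sqrt{N-2}\,\cosh\rho+\sqrt{N+2}\,\sinh\rho\big),\\
\eta&=|\beta|\cosh\rho+\nu\sinh\rho+1.7\mu^2\big(\sqrt{N+2}+|\mu|\sqrt{N-2}\big).
\end{align*}
\end{lemma}

\begin{proof}
By Lemma \ref{L:Y}, $\ell(g)\le\ell(A)+\rho$, and $\xi=\sinh(\ell(A)+\rho)$.

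Write $Y_k(x)=u_0(x)I+\mathbf u(x)\cdot\bs$ and $2A=(\alpha+i\beta)I+(\mathbf a+i\mathbf b)\cdot\bs$, with $\mathbf a,\mathbf b\in\RR^3$. The values of $\det A$ and $N(A)$ give
\[
|\mathbf a|^2=N+2-\beta^2,\qquad|\mathbf b|^2=N-2-\alpha^2 .
\]
Thus $\nu=|\mathbf b|$ and $|\alpha|\le\sqrt{N-2}$. With $u_0$ and $\mathbf u$ evaluated at $\mu$,
\begin{equation}\label{E:imtr}
\im\tr g=\beta\re u_0+\mathbf b\cdot\re\mathbf u+\mathbf a\cdot\im\mathbf u+\alpha\im u_0 .
\end{equation}
By \eqref{E:parts}, the first two terms contribute at most $|\beta|\cosh\rho+\nu\sinh\rho$.

For the other two, let $\mathbf n\in\RR^3$ be a unit vector and consider the entire functions
\[
f_2(x)=\tfrac12\,\mathbf n\cdot(\mathbf u(x)+\mathbf u(-x)),\qquad f_3(x)=\tfrac12(u_0(x)-u_0(-x)).
\]
By \eqref{E:pauli}, $f_2(\mu)=i\,\mathbf n\cdot\im\mathbf u(\mu)$ and $f_3(\mu)=i\im u_0(\mu)$. We have $\mathbf u(0)=0$, and $u_0'(0)=0$ because $\det Y_k=1$. By parity, $f_j$ therefore vanishes to order at least $j$ at $0$.

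For unitary $U$ we have $|\tr(UY_k)|\le2\cosh\ell(Y_k)$, so $|u_0|$ and $|\mathbf n\cdot\mathbf u|$ are at most $\cosh\ell(Y_k)$. Apply Lemma \ref{L:Y} at the points $\pm x$, where $x=s+iy$ and $|x|=1$. This gives
\[
|f_j(x)|\le\cosh\big(s(c_0+c_2y^2)\big)\cosh(c_1sy)\le\cosh(1.03)\cosh(0.355)<1.7,
\]
since $s(1.39-0.36s^2)$ increases on $[0,1]$ and $|sy|\le\frac12$. By Schwarz's lemma $|f_j(\mu)|\le1.7|\mu|^j$. Inserting these bounds in \eqref{E:imtr} proves the lemma.
\end{proof}

\begin{table}[ht]
\centering
\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|c|c|c|c|}
\hline
$t_k$&$(m,p)$&$|\mu|$&$N$&$|\beta|$&$\nu$&$\xi$&$\eta$\\ \hline
$(0,\,0.237]$&$(1,0)$&0.237&3&0.364&0.364&0.791&0.702\\
$[r,\,1/2)$&$(2,1)$&0.172&3.284&0.514&0.74&0.781&0.780\\
$[0.29,\,0.31]$&$(3,1)$&0.13&3.01&0.59&1.01&0.658&0.800\\
$[0.365,\,0.368]$&$(3,1)$&0.104&3.6&0.51&1.27&0.764&0.696\\
$\{2-\sqrt3\}$&$(4,1)$&0.104&3.6&0.51&1.27&0.764&0.696\\
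$\{\phi^{-2}\}$&$(13,5)$&0.035&4.36&0.683&1.12&0.815&0.730\\ \hline
\end{tabular}

\medskip
\caption{The last six columns contain upper bounds.}\label{Ta:1}
\end{table}

\begin{lemma}\label{L:table}
Let $t_{k-1}\le r$, and let $t_k$ belong to a set in the first column of Table \ref{Ta:1}. Put $\mu=mt_k-p$, with $(m,p)$ from the same row, and choose $A\doteq C^{t_k}_\mu(0)$ with $\det A=-1$. Then $g=AY_k(\mu)$ satisfies
\begin{equation}\label{E:99}
\sinh^4\ell(g)+(\im\tr g)^2\le0.99 .
\end{equation}
\end{lemma}

\begin{proof}
The quantities $\xi$ and $\eta$ of Lemma \ref{L:pert} are nondecreasing in $|\mu|$, $N$, $|\beta|$ and $\nu$. So the last two columns follow from the preceding four by substitution, and in each row $\xi^4+\eta^2<0.99$. The bounds on $|\mu|$ are immediate. It remains to check those on $N$, $|\beta|$ and $\nu$, using \eqref{E:prod}. In this proof only, write $t$ for $t_k$, and let $\epsilon=e^{-\pi it/2}$ and $c=\cos2\pi t$. The sign of $A$ is immaterial.

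For $m=1$ we have $N=3$ and $\tr A=\epsilon$, so $|\beta|=\nu=\sin(\pi t/2)<0.364$.

For $m=2$,
\[
A=\begin{pmatrix}\epsilon^4+1&-\epsilon\\ \epsilon^3&-1\end{pmatrix},\qquad
N=5+2c,\quad|\beta|=\sin2\pi t,\quad\nu^2=3+2c-c^2 .
\]
All three quantities are largest at $t=r$, where $c=-0.85821\ldots$ and $\sin2\pi t=0.51328\ldots$.

For $m=3$,
\[
A=i\begin{pmatrix}\epsilon^9+\epsilon^5+\epsilon&-\epsilon^4-1\\ \epsilon^8+1&-\epsilon^3\end{pmatrix},
\]
so that $N=4+6c+8c^2$ and $\beta=(1+2c)\cos(5\pi t/2)-\cos(3\pi t/2)$. In the third row, $-0.369\le c\le-0.248$ and $|\beta|\le0.504\cdot0.761+0.203$. In the fourth row, $-0.6754\le c\le-0.661$ and $|\beta|\le0.351\cdot0.969+0.163$. In these rows and the next we use $\nu\le\sqrt{N-2}$.

For $m=4$,
\[
A=\begin{pmatrix}\epsilon^{16}+\epsilon^{12}+\epsilon^8+\epsilon^4+1&-\epsilon^9-\epsilon^5-\epsilon\\
\epsilon^{15}+\epsilon^7+\epsilon^3&-\epsilon^8-1\end{pmatrix}.
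\]
At $t=2-\sqrt3$ this gives, to three decimal places, $N=3.520$ and $|\beta|=0.486$.

For $m=13$ and $t=\phi^{-2}$, multiplying out \eqref{E:prod} gives, to three decimal places,
\[
A=\begin{pmatrix}0.052-0.199i&-1.238-0.052i\\-0.985+0.166i&1.002+0.881i\end{pmatrix},
\]
$N=4.355$ and $\tr A=1.054+0.682i$. Hence $\nu<1.12$.
\end{proof}

\begin{lemma}\label{L:cover}
For every irrational $t$, the hypotheses of Lemma \ref{L:table} hold for infinitely many $k$.
\end{lemma}

\begin{proof}
Suppose not. If $t_k\ge r$, then $t_{k-1}\le1/(2+r)=r$ by \eqref{E:two}, and the second row applies. So $t_k<r$ for all large $k$. It follows that, for all large $k$, $t_k$ lies in none of the six sets. In particular $0.237<t_k<r$, and hence $2+r<1/t_k<4.22$. Since $1/t_k$ differs from an integer by $t_{k+1}\in(0.237,r)$, it is one of
\[
3-t_{k+1},\qquad3+t_{k+1},\qquad4-t_{k+1}.
\]
The second form gives $t_k\in[0.29,0.31]$, which is excluded. The third gives $0.265<t_k<0.279$. So the first form at $k$, followed by the third at $k+1$, gives $t_k\in[0.365,0.368]$, which is also excluded. Consequently either the first form holds for all large $k$, or the third does. The maps $s\mapsto1/(3-s)$ and $s\mapsto1/(4-s)$ are contractions of $[0,\frac12]$, so $t_k$ eventually equals one of their fixed points, $\phi^{-2}$ or $2-\sqrt3$. These are excluded by the last two rows.
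\end{proof}

\begin{proof}[Proof of Proposition \ref{P:1}]
Let $k$ run through the indices given by Lemma \ref{L:cover}, and let $\mu$ be as in Lemma \ref{L:table}. The numbers $\lambda_k=\omega_{k-1}\mu\in\ZZ t+\ZZ$ are nonzero and tend to $0$, so $\lambda_k=n_kt-p_k$ with $|n_k|\to\infty$. By \eqref{E:ren}, $C^t_{\lambda_k}(0)$ is represented by a matrix of determinant $-1$ satisfying \eqref{E:99}. These matrices are bounded. Let $g$ be the limit of a subsequence on which $n_k$ has constant sign. By Lemma \ref{L:unit}(iii), $g$ and $\theta(g)$ lie in $G$. One of them lies in $\Gamma^+$, by \eqref{E:sym}. Since $\Gamma^+\Gamma\subset\Gamma^+$, we conclude that
\begin{equation}\label{E:rec}
I\in\Gamma^+(t)\quad\text{and}\quad\Gamma^+(t)=\Gamma(t)\qquad\text{for every irrational }t.
\end{equation}
Now take $\mu=nt$ in \eqref{E:shift} and evaluate at $\infty$, which is fixed by $\sigma$. We find that for each $g\in\Gamma$ there are $n_j\to+\infty$ with
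\begin{equation}\label{E:lim}
\lim_{j\to\infty}z_{n_j+n}=g(z_n)\qquad\text{for all }n\in\ZZ .
\end{equation}
By \eqref{E:z}, the case $g=I$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:1}]
Roots of unity are covered by \cite{BM04}. For any other $q$, let $n_j$ be as in Proposition \ref{P:1}. The maps $S_{n_j+2}$ converge to the M\"obius map $S_2$ at the three points $-1,\infty,0$, and hence they converge to it in $\Mob$. If $S_n(v_n)\to f$ and $S_n(w_n)\to f$, then $v_{n_j+2}$ and $w_{n_j+2}$ both tend to $S_2^{-1}(f)$. So their chordal distance tends to $0$.
\end{proof}

\section{Density of the Convergents}

In view of \eqref{E:lim}, we must show that $G$ is large. Being closed, $G$ is a Lie group, and its identity component $G^0$ is open in it. Condition (i) of Lemma \ref{L:unit} holds near $I$. Hence there is an open neighbourhood $\mathcal N$ of $I$ in $\Mob$ such that
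\begin{equation}\label{E:nbd}
\Gamma\cap\mathcal N\subset G^0 .
\end{equation}

\begin{lemma}\label{L:Lie}
One of the following holds.
\begin{itemize}
\item[(a)] $G^0$ fixes a point of $\Ch$.
\item[(b)] $G^0=PSU(2)$.
\item[(c)] $G^0$ is conjugate to $PSL_2(\RR)$ by a unitary matrix.
\item[(d)] $G^0=\Mob$.
\end{itemize}
\end{lemma}

\begin{proof}
The Lie algebra of $G$ is stable under $X\mapsto-X^*$. So it has the form $(\mathcal P+i\mathcal K)\cdot\bs$, with subspaces $\mathcal P,\mathcal K\subset\RR^3$. Closure under brackets means that the vector products satisfy
\[
\mathcal K\times\mathcal K\subset\mathcal K,\qquad\mathcal P\times\mathcal P\subset\mathcal K,\qquad\mathcal K\times\mathcal P\subset\mathcal P .
\]
If $\dim\mathcal K\ge2$, then $\mathcal K=\RR^3$ and $\mathcal P$ is $0$ or $\RR^3$, which gives (b) or (d). Suppose $\dim\mathcal K\le1$. If $\dim\mathcal P\ge2$, then $\mathcal P$ is a plane and $\mathcal K$ is its normal line, which gives (c). Otherwise the third inclusion forces $\mathcal P$ and $\mathcal K$ to lie in one line $\RR\mathbf n$. An eigenvector of $\mathbf n\cdot\bs$ then gives (a).
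\end{proof}

The next lemma compares growth rates on different horizontal lines, a device that goes back to Herman \cite{H83}.

\begin{lemma}\label{L:irr}
Let $t$ be irrational, $C=C^t$, and let $L$ be a subgroup of finite index in $\ZZ t+\ZZ$. There is no holomorphic map $h:\CC\to\Ch$ satisfying
\begin{equation}\label{E:h}
h(x)=C_\lambda(x)\big(h(x+\lambda)\big)
\end{equation}
for all $\lambda\in L$. Nor is there a holomorphic map $\Phi:\CC\to GL_2(\CC)$ satisfying
\begin{equation}\label{E:Phi}
\Phi(x)=C_\lambda(x)\,\Phi(x+\lambda)\,C_\lambda(\bar x)^*
\end{equation}
for all $\lambda\in L$.
\end{lemma}

\begin{proof}
Choose an even integer $d>0$ with $d,dt\in L$. Then $h$ or $\Phi$ would have period $d$. Let $e^{\pi y_0}=3$. For $n\ge0$,
\begin{equation}\label{E:growth}
\|C_{nt}(s+iy)\|\le(1+e^{\pi y})^n,\qquad\|C_{nt}(iy_0)\|\ge2^n .
\end{equation}
The second bound holds because the upper left entries $e_n$ satisfy $e_0=1$, $e_{-1}=0$ and $|e_{n+1}|\ge3|e_n|-|e_{n-1}|$.

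If $\Phi$ exists, then for $d\mid n$,
\[
C_{nt}(iy_0)=\Phi(iy_0)\,\theta(C_{nt}(-iy_0))\,\Phi(iy_0+nt)^{-1}.
\]
By periodicity and \eqref{E:growth} this gives $2^n=O((4/3)^n)$, which is false.

Suppose $h$ exists. A meromorphic function on $\CC/d\ZZ\cong\CC\setminus\{0\}$ is a quotient of holomorphic functions without common zeros. So $h=v_1/v_2$ for an entire, nowhere zero column vector $v=(v_1,v_2)^T$ of period $d$; this is also true if $h\equiv\infty$. Then
\[
C_{dt}(x)v(x+dt)=\kappa(x)v(x),
\]
where $\kappa$ is entire, zero-free and of period $d$. Let $\chi(y)$ be the mean of $\log|\kappa|$ on the line $\im x=y$. Since $\log|\kappa|$ is harmonic, $\chi$ is an affine function. Taking logarithms of norms in the last equation and averaging gives $|\chi(y)|\le d\log(1+e^{\pi y})$. Letting $y\to-\infty$ shows that $\chi\equiv0$.

Let $V(x)\in SU(2)$ have first column $v(x)/|v(x)|$. On the line $\im x=y_0$ the matrix $V(x)^{-1}C_{dt}(x)V(x+dt)$ is continuous, periodic and upper triangular, and the logarithms of the moduli of its diagonal entries have mean zero. Fix $\delta>0$. Averages of a continuous function along an irrational rotation converge uniformly, so the product of $n$ successive values of either diagonal entry is uniformly $O(e^{\delta n})$. Hence $\|C_{ndt}(iy_0)\|=O(ne^{\delta n})$. For small $\delta$ this contradicts \eqref{E:growth}.
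\end{proof}

By Lemma \ref{L:Y} and Montel's theorem, every sequence of indices $k\to\infty$ has a subsequence along which
\begin{equation}\label{E:sub}
t_k\to t',\qquad U_k\to U,\qquad Y_k\to Y,
\end{equation}
the last convergence being locally uniform in the strip $|\re x|<1$.

\begin{lemma}\label{L:bdd}
If $\liminf t_k>0$, then $G=\Mob$.
\end{lemma}

\begin{proof}
Take limits as in \eqref{E:sub}. The map $s\mapsto\langle1/s\rangle$ is continuous on $(0,\frac12]$ and sends each rational to $0$ in finitely many steps. So $t'$ is irrational. For $\mu\in\ZZ t'+\ZZ$ with $|\mu|<1$, define
\[
E_\mu(x)=Y(x)^{-1}C^{t'}_\mu(x)\,Y(x+\mu)
\]
whenever $x$ and $x+\mu$ lie in the strip. Passing to the limit in \eqref{E:ren} shows that $E_\mu(0)\in U\Gamma U^{-1}$.

Apply \eqref{E:rec} to $t'$. It gives nonzero $\mu_j\to0$ with $C^{t'}_{\mu_j}(0)\to I$, and hence $E_{\mu_j}(0)\to I$, in $\Mob$. Let $H=UG^0U^{-1}$, and fix any $m$ so large that $E_{\mu_m}(0)\in U\mathcal NU^{-1}$. As $j\to\infty$,
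\[
E_{\mu_j+\mu_m}(0)\doteq E_{\mu_j}(0)\,E_{\mu_m}(\mu_j)\longrightarrow E_{\mu_m}(0).
\]
By \eqref{E:nbd}, both $E_{\mu_j+\mu_m}(0)$ and $E_{\mu_j}(0)$ lie in $H$ for large $j$. Therefore
\begin{equation}\label{E:inH}
E_{\mu_m}(\mu_j)\in H\qquad\text{for all large }j.
\end{equation}

In case (a) of Lemma \ref{L:Lie}, let $H$ fix the point $w$. By \eqref{E:inH} and the identity theorem, $E_{\mu_m}(x)$ fixes $w$ for all $x$ in its domain. So $h(x)=Y(x)(w)$ satisfies \eqref{E:h} there, with $C=C^{t'}$ and $\lambda=\mu_m$. In cases (b) and (c) there is an invertible Hermitian matrix $Q$ with $gQg^*=Q$ for all $g\in H$. The identity theorem now gives $E_{\mu_m}(x)QE_{\mu_m}(\bar x)^*=Q$. So $\Phi(x)=Y(x)QY(\bar x)^*$ satisfies \eqref{E:Phi} with $C=C^{t'}$ and $\lambda=\mu_m$.

The functions $h$ and $\Phi$ do not depend on $m$. In each case the equation for one value of $m$ continues the function from the strip to $\CC$, and the equations for all other large $m$ persist by analytic continuation. The set of $\lambda$ for which the equation holds is a subgroup of $\ZZ t'+\ZZ$. It contains arbitrarily small nonzero numbers, so it is not cyclic, and it therefore has finite index. This contradicts Lemma \ref{L:irr}. Only case (d) remains.
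\end{proof}

\begin{lemma}\label{L:unb}
Suppose that $t_{k-1}\to0$ and $t_k\to t'$ along a subsequence. Then case \textup{(c)} or \textup{(d)} of Lemma \ref{L:Lie} holds. Moreover, $G$ contains an element of determinant $-1$ whose trace is a positive multiple of $e^{-\pi it'/2}$.
\end{lemma}

\begin{proof}
We may assume \eqref{E:sub}, and we first identify $Y$. With $w_k(x)=W_{k-1}(\omega_{k-1}x)$ we have
\begin{gather*}
Y_k(x)=w_k(x)\,Y_{k-1}(t_{k-1}x)\,w_k(0)^{-1},\\
w_k(x+1)=\pm\sigma w_k(x)\,T(t_{k-1}(x+\tfrac12)).
\end{gather*}
By \eqref{E:W} and the second relation, the $w_k$ are locally bounded on $\CC$. Along a further subsequence they converge to an entire $w:\CC\to SL_2(\CC)$, which is unitary on the imaginary axis and satisfies
\[
w(x+1)=\pm\sigma w(x)T(0),\qquad\|w(x)\|\le\phi\quad(0\le\re x\le1).
\]
The matrix $P=(2T(0)-I)/\sqrt5$ is Hermitian, unitary and traceless, and $T(0)=P\phi^{P}$. The function $w(x)\phi^{-xP}$ is bounded on $0\le\re x\le1$ and unitary on both edges, so its norm there is at most $1$. Its determinant is $1$, so it is unitary throughout the strip, and being holomorphic it is constant. Thus $w(x)=w(0)\phi^{xP}$, and the functional equation gives $w(0)Pw(0)^{-1}=\pm\sigma$. By Lemma \ref{L:Y} and Cauchy's estimates, $Y_{k-1}(t_{k-1}x)\to I$. Hence, locally uniformly on $\CC$ and for one choice of sign,
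\[
Y_k(x)\to Y(x)=\diag(\phi^{\pm x},\phi^{\mp x}).
\]

Take $\mu=1$ and $\mu=t_k$ in \eqref{E:ren}. We find that $U\Gamma U^{-1}$ contains
\[
D=\sigma Y(1),\qquad
B=T(t'/2)Y(t')=\begin{pmatrix}ve^{-\pi it'/2}&v^{-1}\\v&0\end{pmatrix},
\]
where $v=\phi^{\pm t'}$. Both lie in $UGU^{-1}$. For $D$ this holds because $\theta(D)=D^{-1}$. For $B$, the expression in Lemma \ref{L:unit}(ii) equals
\[
3-v^4+2v^2\cos\pi t'\ge3-\phi^2>0,
\]
since $0\le t'\le\frac12$. This proves the last assertion of the lemma.

The map $D$ is $z\mapsto-\phi^{\pm2}z$, while $BDB^{-1}$ has the fixed points $B(0)=\infty$ and $B(\infty)=e^{-\pi it'/2}$. Their commutator is therefore a nontrivial translation. Conjugating it by powers of $D$ gives arbitrarily small translations. So $G^0$ contains a parabolic element $g$, which excludes (b). It also contains $\theta(g)$, whose only fixed point is antipodal to that of $g$. This excludes (a).
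\end{proof}

\begin{proof}[Proof of Theorem \ref{T:1}]
Let $\Lambda$ be the set of limit points of $z_n$ as $n\to+\infty$. It is closed, and by \eqref{E:lim} it contains the $G^0$-orbit of $z_n$ for every $n\in\ZZ$. By Lemmas \ref{L:bdd} and \ref{L:unb}, we are in case (c) or (d). In case (d) it is clear that $\Lambda=\Ch$.

In case (c) the orbits of $G^0$ are a great circle and the two open hemispheres bounded by it. The four points
\[
z_{-1}=0,\qquad z_0=\infty,\qquad z_1=\epsilon,\qquad z_2=\epsilon(1+q)
\]
do not lie on one circle, because $q$ is not real. So some $z_n$ lies in one of the open hemispheres. By \eqref{E:sym},
\[
\iota(z_n)=\theta(C^t_{nt}(0))(0)=C^t_{-nt}(0)(0)=z_{-n-1},
\]
and this point lies in the other hemisphere. Thus $\Lambda$ contains both hemispheres, and again $\Lambda=\Ch$. The theorem follows from \eqref{E:z}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
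It suffices to prove that $G=\Mob$. Indeed, the triples $(g(z_{-1}),g(z_0),g(z_1))$ with $g\in\Mob$ are all the triples of distinct points, and \eqref{E:lim} and \eqref{E:z} then give the result.

By Lemma \ref{L:bdd} we may assume that $\liminf t_k=0$. By Lemma \ref{L:unb} we need only exclude case (c). In that case $G$ normalizes $G^0$ and so preserves its invariant circle. Hence
\begin{equation}\label{E:real}
(\tr g)^2/\det g\in\RR\qquad\text{for all }g\in G.
\end{equation}
Let $0<\delta<\limsup t_k$. There are infinitely many $k$ with $t_{k-1}\le\delta<t_k$. If $t_{k-1}\to0$ along a subsequence of them, then Lemma \ref{L:unb} applies with some $t'\in[\delta,\frac12]$, contrary to \eqref{E:real}. So the sequence $\{t_k\}$ has a limit point $t'\in(0,\delta]$.

For this $t'$, take limits as in \eqref{E:sub}. By \eqref{E:ren}, $g=T(t'/2)Y(t')$ lies in $U\Gamma U^{-1}$. By Lemma \ref{L:Y} and Cauchy's estimates,
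\[
Y(t')=I+t'Y'(0)+O(t'^2),\qquad Y'(0)=O(1),
\]
with absolute constants. The matrix $Y'(0)$ is Hermitian, since $Y$ is unitary on the imaginary axis. So $\tr(T(0)Y'(0))$ is real, and
\[
g=T(0)+O(t'),\qquad\re\tr g=1+O(t'),\qquad\im\tr g=-\tfrac{\pi}{2}t'+O(t'^2).
\]
Since $\sinh\ell(T(0))=\frac12$, Lemma \ref{L:unit}(iii) shows that $g\in UGU^{-1}$ if $\delta$ was chosen small enough. For small $\delta$ we also have $(\tr g)^2\notin\RR$, while $\det g=-1$. This contradicts \eqref{E:real}.
\end{proof}

\section{Concluding Remarks}

Theorem \ref{T:1} has no exceptions, but we do not know whether the hypothesis of Theorem \ref{T:2} can be removed. When $t_k\to0$, our argument does not exclude case (c) of Lemma \ref{L:Lie}. The proofs use compactness, and they give no estimate for the first $n$ at which $K_n(q)$ enters a given disc.

The continued fraction with partial numerators $zq^n$, where $z=e^{2\pi ix}$ and $x$ is real, corresponds to the matrices $C^t_\lambda(x)$. We have relied on the fact that the symmetry \eqref{E:sym} fixes the point $x=0$, so the method does not determine the behaviour of that fraction for general $z$ on the unit circle.

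\end{document}
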